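\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,mathtools,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Measurable rigidity of analytic quasi-periodic cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every measurable conjugacy between an analytic one-frequency $\GL(m,\C)$ cocycle and a Diophantine diagonal constant is analytic. The dimension is arbitrary, and we assume neither integrability of the conjugacy nor closeness of the cocycle to a constant.
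\end{abstract}
\maketitle

\section{Introduction}

Consider the quasi-periodic cocycle
\[
(\alpha,A):\T\times\C^m\to\T\times\C^m,\qquad (x,\xi)\mapsto(x+\alpha,A(x)\xi),
\]
where $\T=\R/\Z$, $\alpha$ is irrational and $A\in C^\omega(\T,\GL(m,\C))$. We write its iterates as $(k\alpha,A_k)$, $k\in\Z$. The choice
$A=\left(\begin{smallmatrix}E-v&-1\\1&0\end{smallmatrix}\right)$
gives the Schr\"odinger cocycle, and $v(x)=2\lambda\cos2\pi x$ gives the almost Mathieu cocycle. Cocycles of dimension $2\ell$ arise by Aubry duality from the long-range operators
\begin{equation}\label{long}
(H_xu)_n=\sum_{k\in\Z}w_ku_{n+k}+v(x+n\alpha)u_n,\qquad n\in\Z,
\end{equation}
where $v$ is a real trigonometric polynomial of degree $\ell\ge1$ and $w_k=\overline{w_{-k}}$ decays exponentially.

The cocycle is \emph{diagonally reducible} if there is $B:\T\to\GL(m,\C)$ with
\begin{equation}\label{conj}
B(x+\alpha)^{-1}A(x)B(x)=\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_m).
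\end{equation}
The columns of $B$ are then Floquet solutions. Ergodic theory and spectral theory usually deliver such solutions in rough form, for instance as Fourier transforms of eigenfunctions, while applications need them to be analytic. The \emph{rigidity problem} asks whether a measurable solution of \eqref{conj} must be analytic when $\alpha$ and $\Lambda$ are Diophantine. For $m=1$ the answer is classical. For $m\geq2$ the known answers are of two kinds.

The first kind is \emph{local}. Hou and You \cite{HY} proved rigidity for analytic $\mathrm U(m)$ cocycles close to a constant. Hou and Popov \cite{HP} treated Gevrey classes, and Karaliolios \cite{Ka} treated smooth cocycles in compact Lie groups. These KAM results allow several frequencies, but the group is compact, so the conjugacy is bounded.

The second kind is \emph{global}. Here there is one frequency, and renormalization reduces the problem to the local one when $\alpha$ is recurrent Diophantine. Two settings have been treated:
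\begin{itemize}
\item Compact groups. Renormalization was developed for $\mathrm{SU}(2)$ by Krikorian \cite{K1}, and Fr\k{a}czek \cite{Fr} studied the degree as a measurable invariant. Global rigidity theorems appear in \cite{HP,Ka}.
\item The group $\SL(2,\R)$. Krikorian \cite{K2} proved rigidity for continuous conjugacies. Avila and Krikorian \cite{AK} needed only an $L^2$ conjugacy to rotations, together with a Diophantine fibered rotation number. In the analytic category, Avila's almost reducibility theorem \cite{A2} removes the recurrence condition on $\alpha$.
\end{itemize}
In both settings, boundedness or square integrability of the conjugacy is what controls the derivatives of the iterates. To our knowledge, the problem has remained open for merely measurable conjugacies in noncompact groups, even in $\SL(2,\R)$.

Our starting point is a recent note of Wang, You and Zhou \cite{WYZ}. They observed that once a cocycle is analytically diagonally reducible, every $L^2$ Floquet solution is analytic, and they deduced Anderson localization for long-range operators. The method was extended to analytic potentials in \cite{LWYZ}. In those papers the analytic conjugacy is an input, supplied by KAM theory at small coupling. We show that a full set of measurable Floquet solutions produces it.

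Write $e(x)=e^{2\pi ix}$. We call $(\alpha,\Lambda)$ \emph{Diophantine} if there are $\gamma>0$ and $\tau\ge1$ such that, for all $i,j$ and all $l\in\Z$,
\begin{equation}\label{DC}
\lambda_i/\lambda_j=e(l\alpha)\quad\text{or}\quad|\lambda_i/\lambda_j-e(l\alpha)|\ge\gamma(1+|l|)^{-\tau}.
\end{equation}
The case $i=j$ says that $\alpha$ is Diophantine. For such $\alpha$, the condition holds for $\Lambda=I$ and for almost every unitary diagonal $\Lambda$.

\begin{theorem}\label{main}
Let $A\in C^\omega(\T,\GL(m,\C))$ and let $(\alpha,\Lambda)$ be Diophantine. If a measurable $B:\T\to\GL(m,\C)$ satisfies \eqref{conj} almost everywhere, then $B$ agrees almost everywhere with an element of $C^\omega(\T,\GL(m,\C))$.
\end{theorem}

The arithmetic condition cannot be dropped. Suppose that $|\lambda-e(l_n\alpha)|\le e^{-l_n}$ for an increasing sequence of positive integers $l_n$, and put $g=\sum n^{-1}e(l_nx)\in L^2$. Then $f=g(\cdot+\alpha)-\lambda g$ is analytic and $g$ is not, yet $\left(\begin{smallmatrix}1&g\\0&1\end{smallmatrix}\right)$ conjugates $\left(\begin{smallmatrix}\lambda&f\\0&1\end{smallmatrix}\right)$ to $\operatorname{diag}(\lambda,1)$.

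Part of the argument works for every frequency. Let $L_1(y)\ge\dots\ge L_m(y)$ be the Lyapunov exponents of $(\alpha,A(\cdot+iy))$. Following Avila \cite{A1}, an $\SL(2,\R)$ cocycle with $L_1(0)=0$ is \emph{subcritical} if $L_1(y)=0$ for all small $|y|$, and \emph{critical} otherwise.

\begin{theorem}\label{rot}
Let $\alpha$ be irrational and let $A\in C^\omega(\T,\SL(2,\R))$ be homotopic to a constant. If $B(x+\alpha)^{-1}A(x)B(x)\in\SO(2)$ almost everywhere for some measurable $B:\T\to\SL(2,\R)$, then $(\alpha,A)$ is subcritical.
\end{theorem}

Subcritical cocycles are almost reducible \cite{A2}. Together with Eliasson's local theorem \cite{El}, this removes the $L^2$ hypothesis from the analytic case of the Avila--Krikorian theorem. We record two further consequences. The first applies to the almost Mathieu cocycle with $\lambda=1$ at every energy in the spectrum, since all these energies are critical \cite{A1}.

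\begin{corollary}\label{graph}
Let $\alpha$ be irrational and let $(\alpha,A)$ be a critical $\SL(2,\R)$ cocycle homotopic to a constant. Every ergodic invariant probability measure of its action on $\T\times\R\mathbb P^1$ is carried by a measurable graph with one or two points in each fiber. No invariant probability measure is absolutely continuous.
\end{corollary}

\begin{corollary}\label{loc}
Let $\alpha$ be Diophantine, and suppose that $E$ is an eigenvalue of the operator \eqref{long} at phases $x_1,\dots,x_{2\ell}$ with $\|x_i-x_j-l\alpha\|_\T\ge\gamma(1+|l|)^{-\tau}$ for all $i\ne j$ and $l\in\Z$. Then the dual cocycle at $E$ is analytically diagonally reducible, and the corresponding eigenfunctions decay exponentially. No smallness of $w$ is required.
\end{corollary}

The proof follows the rigidity argument of \cite{WYZ}. We take the rough solution as given and read it in an analytic frame in which the cocycle is constant. The rotation then forces each coordinate to be a single Fourier mode. The difficulty is that we have to build the frame, and we do so in three stages. First we rescale near a point of approximate continuity of $B$, as in \cite{AK}, with a weak-type inequality for logarithmic derivatives in place of the $L^2$ estimate. This shows that the Lyapunov exponents are constant in a strip. Next, a dimension count gives an approximate linear recurrence for all solutions, which improves subexponential growth in the strip to polynomial growth. Finally, polynomial growth allows ergodic averages to converge to an analytic conjugacy. No KAM scheme is used. We do not treat several frequencies or Jordan blocks, and we do not claim that \eqref{DC} is the optimal condition.

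\section{Ergodic averages and dynamical rigidity}

We denote by $q_n$ the continued fraction denominators of $\alpha$, and by $\|\cdot\|_\T$ the distance to $\Z$. We use three standard facts.
\begin{itemize}
\item[(F1)] $1/(2q_n)<\|q_{n-1}\alpha\|_\T<1/q_n$.
\item[(F2)] Let $q$ be a denominator, and let $k$ run over $q$ consecutive integers. The points $k\alpha$ come within $2/q$ of every point of $\T$, and at most $12$ of them satisfy $\|k\alpha\|_\T\le4/q$.
\item[(F3)] If $\alpha$ is Diophantine with exponent $\tau$, the largest denominator not exceeding $N$ is at least $cN^{1/\tau}$.
\end{itemize}
The following proposition is the rigidity statement on which Theorem \ref{main} rests.

\begin{proposition}\label{core}
Let $(\alpha,\Lambda)$ be Diophantine, with $|\lambda_j|=1$ for all $j$. Suppose that $A$ is holomorphic and invertible on $|\im z|\le h$, and that
\begin{equation}\label{poly}
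\|A_k(z)\|\le C(1+|k|)^C,\qquad k\in\Z,\quad|\im z|\le h.
\end{equation}
Then every measurable solution $B$ of \eqref{conj} agrees almost everywhere with an analytic invertible one.
\end{proposition}

\begin{proof}
Let $\|\cdot\|_0$ and $\|\cdot\|_1$ be the $C^0$ and $C^1$ norms on $\T$. Put $\kappa=1/(4\tau)$ and $\sigma=\kappa/100$. On matrix functions define
\[
\cT\Phi(x)=A(x-\alpha)\Phi(x-\alpha)\Lambda^{-1},\qquad
\cT_0Y(x)=\Lambda Y(x-\alpha)\Lambda^{-1},\qquad
\cM_n=\frac1n\sum_{k=0}^{n-1}\cT^k.
\]
The invertible fixed points of $\cT$ are the solutions of \eqref{conj}, and $\cT^k(\Phi Y)=(\cT^k\Phi)(\cT_0^kY)$.

The operator $\cT_0$ multiplies the $l$-th Fourier mode of the entry $(i,j)$ by $e(-l\alpha)\lambda_i/\lambda_j$. If this number is not $1$, then by \eqref{DC} the average of its first $n$ powers has modulus at most
\[
\min\{1,C(1+|l|)^\tau/n\}\le C(1+|l|)^{1/4}n^{-\kappa}.
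\]
Let $\overline Y$ be the sum of the modes of $Y$ fixed by $\cT_0$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{mean}
\Big\|\frac1n\sum_{k=0}^{n-1}\cT_0^kY-\overline Y\Big\|_0\le Cn^{-\kappa}\|Y\|_1.
\end{equation}

\emph{Step 1: slow growth on the circle.} For $|k|\ge2$, the functions $\psi_k=\log^+\|A_k\|/\log|k|$ are subharmonic on the strip and bounded by a constant $C$. Since $\|A_k(x)\|\le\|B(x+k\alpha)\|\,\|B(x)^{-1}\|$, they tend to zero in measure on $\T$. Fix $0<y<h$, and majorize $\psi_k$ by the Poisson integral of its boundary values in each half of the strip. Bounded convergence gives
\[
\limsup_{|k|\to\infty}\max_x\psi_k(x\pm iy)\le Cy/h.
\]
As $y$ is arbitrary, the maximum principle and Cauchy's estimate yield
\begin{equation}\label{slow}
\|A_k\|_1\le C_s(1+|k|)^s\qquad\text{for every }s>0.
\end{equation}
In particular, $\cT^k$ has norm at most $CN^\sigma$ on $C^0$ and on $C^1$ for $0\le k\le2N$.

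\emph{Step 2: approximate conjugacies.} By Lusin's theorem, there is a compact set $X$ of positive measure on which $B$ is continuous and along whose orbits \eqref{conj} holds. Fix a density point $x_*\in X$ and put $B_*=B(x_*)$. Choose a smooth $\phi_N\ge0$ of integral one, supported within $N^{-\sigma}$ of $x_*$, with $\|\phi_N\|_0\le CN^\sigma$ and $\|\phi_N\|_1\le CN^{2\sigma}$. Set $B_N=\cM_N(\phi_NB_*)$. By \eqref{slow} and telescoping,
\begin{equation}\label{approx}
\|B_N\|_1\le CN^{3\sigma},\qquad\|\cT^kB_N-B_N\|_0\le CkN^{-1+2\sigma}\quad(0\le k\le N).
\end{equation}

We claim that $B_N(x_*)\to B_*$. Suppose that $0\le k<N$ and that $x=x_*-k\alpha$ lies in the support of $\phi_N$. Since $x_*$ is a density point, for large $N$ there is $t$ with $|t|\le N^{-\sigma}$ such that both $x+t$ and $x_*+t$ lie in $X$. Then
\[
A_k(x+t)=B(x_*+t)\Lambda^kB(x+t)^{-1}=B_*\Lambda^kB_*^{-1}+o(1),
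\]
uniformly in $k$. Also $\|A_k(x+t)-A_k(x)\|\le CN^{-\sigma/2}$, by \eqref{slow} with $s=\sigma/2$. Hence
\[
B_N(x_*)=\frac1N\sum_{k=0}^{N-1}\phi_N(x_*-k\alpha)\,(B_*+o(1)).
\]
The total weight tends to $1$ by \eqref{mean} applied to $\phi_NI$. This proves the claim.

By (F2) and (F3), every $x\in\T$ lies within $CN^{-2\kappa}$ of a point $x_*+k\alpha$ with $0\le k\le N^{1/2}$. By \eqref{approx},
\[
B_N(x)=A_k(x_*)B_N(x_*)\Lambda^{-k}+O\big(N^{-1/2+2\sigma}+N^{-2\kappa+3\sigma}\big).
\]
The main term has an inverse of norm at most $CN^\sigma$, and the error is $o(N^{-\sigma})$. So, for large $N$,
\begin{equation}\label{inverse}
\|B_N^{-1}\|_0\le CN^\sigma,\qquad\|B_N^{-1}\|_1\le CN^{5\sigma}.
\end{equation}

\emph{Step 3: an analytic conjugacy.} Let $\Phi\in C^1$, let $n$ be large, and put $N=n^2$ and $Y=B_N^{-1}\Phi$. Since $\cT^k\Phi=(\cT^kB_N)(\cT_0^kY)$, the estimates \eqref{mean}, \eqref{approx} and \eqref{inverse} give
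\[
\|\cM_{n'}\Phi-B_N\overline Y\|_0\le C\big(n^{-1+6\sigma}+n^{-\kappa+16\sigma}\big)\|\Phi\|_1\le Cn^{-\kappa/2}\|\Phi\|_1
\]
for both $n'=n$ and $n'=2n$. From now on $n$ runs over powers of $2$. It follows that $\cM_n\Phi$ converges uniformly to a limit $\cM\Phi$, with
\begin{equation}\label{rate}
\|\cM\Phi-\cM_n\Phi\|_0\le Cn^{-\kappa/2}\|\Phi\|_1.
\end{equation}
The operator $\cM:C^1\to C^0$ is bounded, and $\cT\cM\Phi=\cM\Phi$ by \eqref{slow}.

Taking $\Phi=B_N$ in \eqref{rate} and using \eqref{approx}, we obtain
\[
\|\cM B_N-B_N\|_0\le Cn^{-\kappa/2+6\sigma}+Cn^{-1+4\sigma}\to0.
\]
So $\cM B_N(x_*)$ is invertible for some $N$. Approximating this $B_N$ in $C^1$, we find a trigonometric polynomial $\Phi$ such that $\widetilde B=\cM\Phi$ is invertible at $x_*$. The zero set of $\det\widetilde B$ is closed and invariant, so it is empty.

The functions $\cM_{2n}\Phi-\cM_n\Phi$ are holomorphic. They are $O(n^C)$ on $|\im z|\le h$ by \eqref{poly}, and $O(n^{-\kappa/2})$ on $\T$. By the three lines theorem they are $O(n^{-\kappa/4})$ on a thinner strip. Thus $\widetilde B$ is an analytic solution of \eqref{conj}.

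\emph{Step 4: alignment.} We finish as in \cite[Proposition 2.1]{WYZ}. The entries of $c=\widetilde B^{-1}B$ satisfy $c_{ij}(x+\alpha)=(\lambda_i/\lambda_j)c_{ij}(x)$. By ergodicity $|c_{ij}|$ is constant, so $c_{ij}\in L^2$. Comparing Fourier coefficients, we see that $c_{ij}$ is zero or a single Fourier mode. Hence $B=\widetilde Bc$ has an analytic version. The zero set of its determinant is closed, invariant and not all of $\T$, so it is empty.
\end{proof}

\section{Proof of Theorem \ref{main}}

We need three more inputs to reach the hypotheses of Proposition \ref{core}: the structure theory of complex cocycles, constancy of the Lyapunov exponents in a strip, and a growth estimate. The first is due to Avila, Jitomirskaya and Sadel. Put $L^p=L_1+\dots+L_p$.

\begin{theorem}[\cite{AJS}]\label{ajs}
Let $\alpha$ be irrational and $A\in C^\omega(\T,\GL(m,\C))$. Each function $y\mapsto L^p(y)$ is convex and piecewise affine. If $L^p$ is affine near $0$ and $L_p(0)>L_{p+1}(0)$, then $(\alpha,A)$ has a dominated splitting $\C^m=E^+(x)\oplus E^-(x)$ with $\dim E^+=p$, and both subspaces depend analytically on $x$.
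\end{theorem}

\subsection{The Lyapunov exponents in a strip}
In this subsection $\alpha$ is any irrational number. We begin with a substitute for the $L^2$ derivative estimate of \cite{AK}.

\begin{lemma}\label{weak}
Given $0<h\le1$, $M\ge1$ and $\epsilon>0$, there is $C$ with the following property. Let $F$ be a $1$-periodic holomorphic $m\times m$ matrix function on $|\im z|\le h$ with $\|F\|\le e^{Mk}$, where $k\ge1$. Then, for $x\in\T$ outside a set of measure $\epsilon$,
\[
\|F(x+\zeta)\|\le C(1+\|F(x)\|)\,e^{C(k|\zeta|)^{3/2}},\qquad|\zeta|\le h/4.
\]
\end{lemma}

\begin{proof}
It suffices to treat one entry $f$. If $|f|\le1$ on $\T$, the three lines theorem gives the bound. Otherwise, Jensen's formula and Harnack's inequality give $f=e^g\prod_{j\le d}(z-z_j)$ on the rectangle $[-1,2]+i[-h/2,h/2]$, with $d\le Ck$ and $|g'|\le Ck$. Since $\log|1+w|\le\operatorname{Re}w+2|w|^{3/2}$ for all $w\in\C$, we have for $x\in[0,1]$
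\[
\log\frac{|f(x+\zeta)|}{|f(x)|}\le Ck|\zeta|+|\zeta|\,\Big|\sum_j\frac1{x-z_j}\Big|+2|\zeta|^{3/2}\sum_j|x-z_j|^{-3/2}.
\]
The inequality of Macintyre and Fuchs \cite{MF}, a form of the weak $(1,1)$ bound for the Hilbert transform, says that $|\sum_j(x-z_j)^{-1}|>s$ on a subset of $\R$ of measure at most $Cd/s$. So the first sum is at most $tk$ outside a set of measure $C/t$.

By the Hardy--Littlewood maximal inequality, outside another set of measure $C/t$ we have $\#\{j:|x-z_j|\le r\}\le tkr$ for all $r>0$. The $j$-th nearest zero is then at distance at least $j/(tk)$, so the second sum is at most $3(tk)^{3/2}$. Now take $t$ large.
\end{proof}

For an integer $J\ge1$ define the set of return times
\[
\cK_{n,J}=\{k\in\Z:\ Jq_n\le k<(J+1)q_n,\ \|k\alpha\|_\T\le4/q_n\}.
\]
By (F2), it has at most $12$ elements.

\begin{lemma}\label{blow}
Let $B$ be measurable, and put $R_k(x)=B(x+k\alpha)^{-1}A_k(x)B(x)$. Suppose that $\|R_1\|\le1$ almost everywhere. For each $J$ there are points $x_n\in\T$ such that the functions
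\[
G_{n,k}(\zeta)=B(x_n)^{-1}A_k(x_n+\zeta/q_n)B(x_n),\qquad k\in\cK_{n,J}\cup\{q_{n-1}\},
\]
have the following properties for large $n$.
\begin{enumerate}
\item $\|G_{n,k}(\zeta)\|\le C\exp\big(C(k|\zeta|/q_n)^{3/2}\big)$ for $|\zeta|\le cq_n$, where $c,C>0$ do not depend on $n$ or $J$.
\item $G_{n,k}(t)-R_k(x_n+t/q_n)\to0$ in measure on $[-2,2]$ as $n\to\infty$, uniformly in $k$.
\item For each choice of sign,
\[
q_nL_1(\pm1/q_n)\le\frac1J\max_{k\in\cK_{n,J}}\max_{-2\le t\le2}\log^+\|G_{n,k}(t\pm i)\|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $K_0$ such that $\|B^{\pm1}\|\le K_0$ outside a set of measure $1/100$. There are at most $13$ values of $k$. So there is a set of $x$ of measure at least $1/2$ on which, for all these $k$, we have $\|B(x)^{\pm1}\|\le K_0$, $\|B(x+k\alpha)\|\le K_0$, $\|R_k(x)\|\le1$, and the conclusion of Lemma \ref{weak} for $F=A_k$ with $\epsilon=1/100$. On this set $\|A_k(x)\|\le K_0^2$, so (1) holds for any $x_n$ in it.

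Translation is continuous for convergence in measure, so
\[
\int_\T\int_{-6}^6\min\{1,\|B(x+t/q_n)-B(x)\|\}\,dt\,dx\to0.
\]
We may therefore choose $x_n$ in the above set so that the inner integral tends to zero. Since $\|k\alpha\|_\T\le4/q_n$ and $\|R_k\|\le1$, this gives (2).

For (3), consider the segment $\{x_n+(t\pm i)/q_n:-2\le t\le2\}$, taken modulo $1$. By (F2), every point of it returns to it after a time $k\in\cK_{n,J}$. Along successive returns, the cocycle conjugated by $B(x_n)$ is a product of matrices $G_{n,k}(t\pm i)$, and each return takes at least $Jq_n$ steps. Kingman's theorem, applied at a typical point of the segment, gives (3).
\end{proof}

The next proposition is a matrix version of Furstenberg's lemma \cite{Fu} that a Lipschitz circle-valued cocycle of nonzero degree is not a measurable coboundary.

\begin{proposition}\label{regular}
Let $\alpha$ be irrational, and let \eqref{conj} have a measurable solution, where $|\lambda_1|\ge\dots\ge|\lambda_m|$. Then $L_j(y)=\log|\lambda_j|$ for all $j$ and all small $|y|$.
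\end{proposition}

\begin{proof}
Passing to exterior powers and dividing by a constant, it suffices to assume $\|\Lambda\|=1$ and to show that $L_1(y)=0$ for small $|y|$. We have $L_1(0)=0$, because $k^{-1}\log\|A_k\|\to0$ in measure.

Apply Lemma \ref{blow} with $J=1$. The functions $G_{n,k}-\Lambda^k$ are locally uniformly bounded and tend to zero in measure on $[-2,2]$. By Montel's theorem and the identity theorem, they tend to zero locally uniformly in $\C$. Part (3) then gives $\limsup q_nL_1(\pm1/q_n)\le0$. As $L_1$ is convex and piecewise affine, it vanishes near $0$.
\end{proof}

\subsection{Polynomial growth}
For $\SL(2,\R)$, growth bounds of the following type are obtained from almost reducibility \cite{A2}. Almost reducibility arguments for the higher-dimensional centers of dual Schr\"odinger cocycles appear in \cite{GJY}. We give a direct proof for general cocycles.

\begin{proposition}\label{growth}
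Let $\alpha$ be Diophantine, and let $A$ be holomorphic and invertible on $|\im z|\le h$. If $L_j(y)=0$ for all $j$ and all $|y|\le h$, then $\|A_k(z)\|\le C(1+|k|)^C$ for all $k\in\Z$ and $|\im z|\le h/2$.
\end{proposition}

By unique ergodicity \cite{Fm} and the maximum principle, the hypothesis implies
\begin{equation}\label{subexp}
\max_{|\im z|\le h}\log\|A_k(z)\|=o(|k|).
\end{equation}
A \emph{solution at $z$} is a sequence $u_a=A_a(z)\xi$, $a\in\Z$. Its shift by $s$ is a solution at $z+s\alpha$. Let $\Pi_N(z)\subset\ell^2([0,N),\C^m)$ be the $m$-dimensional space of restrictions of solutions at $z$. Let $F_N(z)$ be the exterior product of the $m$ restrictions obtained when $\xi$ runs over the standard basis. It is holomorphic in $z$, and
\[
\|F_N(z)\|^2=\det\sum_{0\le a<N}A_a(z)^*A_a(z).
\]
The matrix on the right is at least $I$ and increases with $N$. Hence $\|F_N\|\ge1$ is nondecreasing in $N$, and $\|A_a\|\le\|F_N\|$ for $0\le a<N$. Put
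\[
\Gamma(N,y)=\max_{|\im z|\le y}\log\|F_N(z)\|.
\]
By \eqref{subexp}, $\Gamma(N,h)=o(N)$.

The linear dependence in the next lemma plays the role of the Cayley--Hamilton identity in Gordon-type arguments. The end of its proof is a standard Phragm\'en--Lindel\"of estimate.

\begin{lemma}\label{step}
Assume \eqref{subexp}. There are an integer $K$ and a constant $C_1$, depending only on $m$, with the following property. Let $q$ be a denominator, $N\ge Kq$ and $0<\delta<y\le h$. If $1+\Gamma(N,y)\le\delta q/K$, then
\[
\Gamma(JN,y-\delta)\le\Gamma(N,y)+C_1J\qquad\text{for every integer }J\ge1.
\]
\end{lemma}

\begin{proof}
Put $r=m^2$ and $\Gamma=\Gamma(N,y)$, and take $K\ge2(r+2)$. By (F2), there is an integer $k$ with
\[
q\le\frac N{2(r+2)}\le k\le\frac N{r+2},\qquad\|k\alpha\|_\T\le\frac2q.
\]
Let $N'=2k$, $N''=(r+2)k$ and $F=F_{N'}\otimes F_{N''}$. Fix a line $\im z=y_0$ with $|y_0|\le y-\delta$, and let $z_*$ maximize $\|F\|$ on it.

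\emph{The solution spaces move slowly.} The function $t\mapsto\max_x\log\|F(x+it)\|$ is convex on $[-y,y]$, with values in $[0,2\Gamma]$. So for $|t-y_0|\le\delta$ it exceeds its value at $y_0$ by at most $2\Gamma|t-y_0|/\delta$. It follows that $\|F\|\le e^2\|F(z_*)\|$ on the disc of center $z_*$ and radius $\delta/(1+\Gamma)\ge K/q$. Put $\epsilon=18(r+1)/K$. By the Schwarz lemma,
\[
\|F(z)-F(z_*)\|\le\epsilon\|F(z_*)\|\qquad\text{for }|z-z_*|\le2(r+1)/q.
\]
If $u\in\Pi_{N'}(z)$, then $u\wedge F_{N'}(z)=0$, whereas $u\wedge F_{N'}(z_*)$ has norm $\operatorname{dist}(u,\Pi_{N'}(z_*))\|F_{N'}(z_*)\|$. Apply $u\wedge{}$ to the first tensor factor of $F(z_*)-F(z)$, and argue in the same way with the second factor. For $|z-z_*|\le2(r+1)/q$ we obtain
\begin{equation}\label{planes}
\operatorname{dist}(u,\Pi_M(z_*))\le\epsilon\|u\|,\qquad u\in\Pi_M(z),\quad M\in\{N',N''\}.
\end{equation}

\emph{An approximate recurrence.} For $0\le j\le r$ define the contraction $S_j$ from sequences on $[0,N'')$ to sequences on $[0,N')$ by $(S_ju)_a=u_{a+jk}$. It maps $\Pi_{N''}(z_*)$ into $\Pi_{N'}(z_*+jk\alpha)$. Let $P$ be the orthogonal projection onto $\Pi_{N'}(z_*)$. By \eqref{planes}, $(1-P)S_j$ has norm at most $\epsilon$ on $\Pi_{N''}(z_*)$.

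The $m^2+1$ maps $PS_j:\Pi_{N''}(z_*)\to\Pi_{N'}(z_*)$ are linearly dependent. Write $\sum c_jPS_j=0$ with $\max|c_j|=1$. Using \eqref{planes} once more,
\begin{equation}\label{rel}
\Big\|\sum_{j=0}^rc_jS_ju\Big\|\le2(r+1)\epsilon\|u\|,\qquad u\in\Pi_{N''}(z),\quad|z-z_*|\le2/q.
\end{equation}

Now let $u$ be a solution at an arbitrary point $z$ of the line. Let $U_\nu\in\C^{mk}$ be its restriction to $[\nu k,(\nu+1)k)$. For each $\nu$, (F2) gives $s\in(\nu k-q,\nu k]$ such that $z+s\alpha$ is within $2/q$ of $z_*$ modulo $1$. The interval $[s,s+N')$ contains block $\nu$, and $[s,s+N'')$ is covered by blocks $\nu-1,\dots,\nu+r+1$. Applying \eqref{rel} to the shift of $u$ by $s$ gives
\begin{equation}\label{rec}
\Big|\sum_{j=0}^rc_jU_{\nu+j}\Big|\le2(r+1)\epsilon\sum_{j=-1}^{r+1}|U_{\nu+j}|.
\end{equation}

\emph{The growth bound.} The polynomials $p(\zeta)=\sum_{j\le r}c_j\zeta^j$ with $\max|c_j|=1$ form a compact set. Hence there is $\rho\in[2,3]$ such that $|p|\ge c$ on $|\zeta|=\rho$, where $c>0$ depends only on $m$. Put $V_\nu=\rho^{-\nu}U_\nu$ for $\nu\ge0$ and $V_\nu=0$ for $\nu<0$. By \eqref{subexp}, $V\in\ell^2$. Let $W_\nu=\sum_jc_j\rho^jV_{\nu+j}$. Plancherel's theorem gives $\|W\|\ge c\|V\|$.

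For $\nu\ge1$ we bound $W_\nu$ by \eqref{rec}. For $\nu\le0$, the term $W_\nu$ involves only $U_0,\dots,U_r$, and it vanishes when $\nu<-r$. Therefore
\[
c\|V\|\le C\epsilon\|V\|+C\|u\|_{\ell^2[0,N)},
\]
with $C$ depending only on $m$. Choose $K$ so large that $C\epsilon\le c/2$. Since $N/k\le2(r+2)$, we conclude that
\[
\|u\|_{\ell^2[0,JN)}\le3^{JN/k}\|V\|\le e^{CJ}\|u\|_{\ell^2[0,N)}
\]
for every solution at $z$. Taking Gram determinants gives $\|F_{JN}(z)\|\le e^{mCJ}\|F_N(z)\|$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{growth}]
Let $q$ be a large denominator, $J=\lfloor\sqrt q\rfloor$ and $T=\lceil4\tau\rceil$. We have $\Gamma(Kq,h)=o(q)$. Apply Lemma \ref{step} $T$ times with this $q$ and $J$ and with $\delta=h/(4T)$, starting from $N=Kq$. Each application adds $C_1J=o(q)$, so the hypothesis of the lemma persists. For $N_0=KqJ^T$ we obtain
\[
\Gamma_0:=\Gamma(N_0,3h/4)=o(q),\qquad N_0\ge Kq^\tau.
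\]

From here on we double the scale. Let $q^{(j)}$ be the largest denominator not exceeding $2^jN_0/K$. By (F3), $q^{(j)}\ge c\,2^{j/\tau}q$. Put $\delta_j=K(1+\Gamma_0+2C_1j)/q^{(j)}$. Then
\[
\sum_{j\ge0}\delta_j\le C(1+\Gamma_0)/q<h/4
\]
once $q$ is large enough, and we fix such a $q$. Lemma \ref{step}, applied with $J=2$, $q^{(j)}$ and $\delta_j$, gives by induction
\[
\Gamma\Big(2^jN_0,\ 3h/4-\sum_{\nu<j}\delta_\nu\Big)\le\Gamma_0+2C_1j.
\]
This proves the bound for $k\ge0$. For $k<0$, apply it to the inverse cocycle.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Order the $\lambda_j$ by decreasing modulus, and let $r_1>r_2>\cdots$ be the distinct moduli. By Proposition \ref{regular} and Theorem \ref{ajs}, the cocycle has an analytic invariant splitting with one summand for each $r_s$. Complex vector bundles over $\T$ are trivial. An analytic frame of a summand is obtained by approximating a continuous frame by trigonometric polynomials and projecting onto the summand. After an analytic conjugacy we may thus assume that $A=\bigoplus_sA^{(s)}$, where all exponents of $A^{(s)}$ on $\T$ equal $\log r_s$.

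The exponents of each block are continuous in $y$, and those of $A$ are constant near $y=0$. So all exponents of $A^{(s)}/r_s$ vanish in a strip. By Proposition \ref{growth}, this cocycle satisfies \eqref{poly} in a thinner strip.

Let $b$ be the component in block $s$ of the $j$-th column of $B$. Then $A^{(s)}_k(x)b(x)=\lambda_j^kb(x+k\alpha)$ almost everywhere. If $|\lambda_j|\ne r_s$, then wherever $b(x)\ne0$ the norm $|b(x+k\alpha)|$ tends to $0$ or to $\infty$ as $k\to\infty$. By Poincar\'e recurrence, $b=0$ almost everywhere. Hence $B$ is block diagonal, and Proposition \ref{core} applies to each of its blocks.
\end{proof}

\section{Proof of Theorem \ref{rot} and of the corollaries}

\begin{proof}[Proof of Theorem \ref{rot}]
As in Proposition \ref{regular}, $L_1(0)=0$. Fix $J$ and apply Lemma \ref{blow}. Write $l=q_{n-1}$. For $k\in\cK_{n,J}\cup\{l\}$, let $\omega_{n,k}/q_n$ be the representative of $k\alpha$ modulo $1$ nearest to $0$.

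Enumerate these at most $13$ indices, and pass to a subsequence along which their number is constant. We keep the letters $k$ and $l$ as labels. Along a further subsequence, $\omega_{n,k}\to\omega_k$ and $G_{n,k}\to G_k$ locally uniformly in $\C$. We have $|\omega_k|\le4$, and $|\omega_l|\ge1/2$ by (F1).

By Lemma \ref{blow}, $G_k$ is entire of order at most $3/2$ and takes values in $\SO(2)$ on $[-2,2]$. By analytic continuation, its eigenvalue on the vector $(1,-i)$ is an entire function without zeros, of modulus one on $\R$. Hadamard's theorem shows that $G_k(\zeta)$ is the rotation by an angle $a_k\zeta+b_k$ with $a_k,b_k\in\R$. In particular $\|G_k(t\pm i)\|=e^{|a_k|}$. Since $l\le q_n$, part (1) of the lemma gives $|a_l|\le C$, independently of $J$.

As $A$ is homotopic to a constant, it has a periodic lift to the universal cover of $\SL(2,\R)$. The cocycle identity
\[
G_{n,k}(\omega_{n,l})\,G_{n,l}(0)=G_{n,l}(\omega_{n,k})\,G_{n,k}(0)
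\]
therefore holds for the induced lifts of the $G_{n,k}$ on $[-5,5]$. Multiply each lift by a central element so that it converges. The central factors cancel in the identity, and in the limit we get $a_k\omega_l=a_l\omega_k$. Thus $|a_k|\le8|a_l|\le C$.

By part (3) of Lemma \ref{blow}, the right derivative of $L_1$ at $0$ is at most $C/J$. Here $J$ is arbitrary, and $L_1$ is even, convex and piecewise affine. So $L_1$ vanishes near $0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{graph}]
We use the classical barycenter argument. An invariant probability measure has the form $\int\nu_x\,dx$, with $A(x)_*\nu_x=\nu_{x+\alpha}$. Suppose that almost no $\nu_x$ has an atom of mass at least $1/2$. Then its conformal barycenter \cite{DE} defines a measurable invariant section with values in the hyperbolic plane. This gives a measurable conjugacy to rotations, contrary to Theorem \ref{rot}.

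In particular, no invariant probability measure is absolutely continuous. For an ergodic one, the invariant set $\{(x,\xi):\nu_x(\{\xi\})\ge1/2\}$ has positive measure, and hence full measure. It has at most two points in each fiber.
\end{proof}

\begin{proof}[Proof of Corollary \ref{loc}]
Write $v(x)=\sum_{|s|\le\ell}v_se(sx)$ and $w(\theta)=\sum_kw_ke(-k\theta)$. The dual cocycle $(\alpha,A_E)$ is the transfer matrix cocycle of the equation
\[
\sum_{|s|\le\ell}v_sU_{n+s}+w(\theta+n\alpha)U_n=EU_n.
\]
It is analytic and takes values in $\GL(2\ell,\C)$. Let $u^j$ be an eigenfunction at the phase $x_j$, and put $\widehat u^j(\theta)=\sum_nu^j_ne(n\theta)\in L^2$. Taking the Fourier transform of the eigenvalue equation shows that the vector
\[
b_j(\theta)=\big(e(sx_j)\,\widehat u^j(\theta+s\alpha)\big)_{s=\ell-1,\dots,-\ell}
\]
satisfies $A_E(\theta)b_j(\theta)=e(x_j)b_j(\theta+\alpha)$ almost everywhere.

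By ergodicity, $b_j\ne0$ almost everywhere, and the rank of $(b_1,\dots,b_r)$ is almost everywhere constant. Suppose that $b_1,\dots,b_r$ are independent and that $b_{r+1}=\sum_{j\le r}f_jb_j$ with measurable $f_j$. Applying $A_E$ gives
\[
f_j(\theta+\alpha)=e(x_j-x_{r+1})f_j(\theta).
\]
Since $x_j-x_{r+1}\notin\Z\alpha+\Z$, all $f_j$ vanish, which is impossible.

So $B=(b_1,\dots,b_{2\ell})$ is a measurable solution of \eqref{conj} with $\lambda_j=e(x_j)$. By Theorem \ref{main}, it is analytic. Each $\widehat u^j$ is an entry of $B$, so $u^j$ decays exponentially.
\end{proof}

\end{document}
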